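\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\newtheorem{define}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{conjecture}{Conjecture}
\newtheorem{THM}{Theorem}

\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\dist}{\textnormal{dist}}
\newcommand{\RM}{\textnormal{RM}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\restate}[2]{\medskip\noindent{\bf #1.} {\sl #2}\medskip}

\begin{document}
\title{List decoding Reed-Muller codes by gluing hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix a finite field $\F_q$ and a degree $d$, and let $\de(d)$ be the relative distance of the Reed-Muller code of $n$-variate polynomials of degree at most $d$. Bhowmick and Lovett proved, for prime $q$, that a ball of radius $\de(d)-\eps$ contains a number of codewords bounded independently of $n$. Their proof rests on higher-order Fourier analysis and gives a bound of Ackermann type.

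We give a short elementary proof. It works over every finite field, and it yields a list size polynomial in $1/\eps$. We also deduce their bound $\exp(cn^{d-e})$ for balls of radius $\de(e)-\eps$, where $e\le d$, by a one-paragraph induction.

Apart from the formula for $\de(d)$, the argument uses Chebyshev's inequality, the pigeonhole principle, and the fact that compatible polynomials on coordinate hyperplanes extend to the whole space.
\end{abstract}

\section{Introduction}

A code is \emph{list decodable} up to a given radius if every ball of that radius contains few codewords. The notion goes back to Elias \cite{Elias} and Wozencraft \cite{Woz}. Half the minimum distance is always such a radius, but how much further one can go depends on the code. This paper concerns Reed-Muller codes in which the field and the degree are fixed and the number of variables grows.

Let $\F=\F_q$. The code $\RM_{\F}(n,d)$ is the set $\calP_d(\F^n)$ of functions $\F^n\to\F$ given by polynomials of total degree at most $d$. Writing $d=\alpha(q-1)+\beta$ with $0\le\beta<q-1$, put
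$$
\de(d)=q^{-\alpha}\left(1-\frac{\beta}{q}\right).
$$
This is the relative distance of the code whenever $d\le n(q-1)$. It is strictly decreasing in $d$, and $\de(0)=1$.

\subsection{Previous Work}

Write $\dist(f,g)$ for the fraction of points at which $f$ and $g$ differ. The largest list at radius $\rho$ has size
$$
\ell(n,d,\rho):=\max_{g:\F^n\to\F}\big|\{f\in\calP_d(\F^n):\dist(f,g)\le\rho\}\big|.
$$
For $d\ge1$ the number of minimum weight codewords grows with $n$, so $\ell(n,d,\de(d))$ is unbounded. Gopalan, Klivans and Zuckerman predicted that this happens at no smaller radius.

\begin{conjecture}[\cite{GKZ08}]\label{conj}
For fixed $q$, $d$ and $\eps>0$, the quantity $\ell(n,d,\de(d)-\eps)$ is bounded as $n\to\infty$.
\end{conjecture}

The case $d=1$ is due to Goldreich and Levin \cite{GL} and to Goldreich, Rubinfeld and Sudan \cite{GRS}. The paper \cite{GKZ08} settled the case $q=2$, with a bound polynomial in $1/\eps$, as well as the case where $q-1$ divides $d$. Gopalan \cite{Gop10} settled $d=2$. For $q=2$, Kaufman, Lovett and Porat \cite{KLP} bounded the lists at larger radii.

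The closest work to ours is that of Bhowmick and Lovett \cite{BL14}, who proved Conjecture~\ref{conj} for all prime fields and extended the bounds of \cite{KLP} to those fields. They combine a weak regularity lemma with three results of higher-order Fourier analysis: regularization of nonclassical polynomials, equidistribution of regular factors, and preservation of degree. Bhattacharyya and Bhowmick \cite{BB15} developed these tools further and proved the conjecture for all finite fields. The extensions to large fields \cite{BL15} and to quotient codes \cite{GKL25} also rely on the structure theory of polynomials.

A combinatorial method, based on sunflowers of leading monomials, was introduced by Amireddy, Behera, Paraashar, Srinivasan and Sudan \cite{ABPSS25} for polynomials on $\{0,1\}^n$. It was extended in \cite{ABSS25} to sums of $d$-juntas on grids. On $\F_q^n$ that result gives the radius $q^{-d}-\eps$, which falls short of $\de(d)-\eps$ when $q>2$.

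\subsection{Our Results}

Our main contribution is an elementary proof of the following theorem. For prime $q$ it is the main theorem of \cite{BL14}, and for general $q$ it appears in \cite{BB15}.

\begin{THM}\label{THM:main}
Let $\F=\F_q$ be a finite field, $d\ge0$ and $\eps>0$. For all $n\ge1$,
$$\ell(n,d,\de(d)-\eps)\le c_{q,d,\eps}.$$
\end{THM}

The second theorem of \cite{BL14} follows quickly, again over every finite field.

\begin{THM}\label{THM:main2}
Let $\F=\F_q$ be a finite field, $0\le e\le d$ and $\eps>0$. For all $n\ge1$,
$$\ell(n,d,\de(e)-\eps)\le\exp\left(c_{q,d,\eps}\,n^{d-e}\right).$$
\end{THM}

The constants in \cite{BL14} are of Ackermann type, and improving them is posed there as an open problem. Our proof gives polynomial dependence on $\eps$ in Theorem~\ref{THM:main}. We are not aware of an earlier bound of this form for general $q$ and $d$.

\begin{THM}\label{THM:poly}
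For every $q$ and $d$ there is $c=c(q,d)$ such that $\ell(n,d,\de(d)-\eps)\le\eps^{-c}$ for all $n\ge1$ and $0<\eps\le1/2$.
\end{THM}

The only result on polynomials that we quote is the classical distance bound, Fact~\ref{fact:dist}. In particular, no regularity lemma, notion of rank or nonclassical polynomial is used, and small characteristic needs no separate treatment.

\subsection{Proof overview}

We induct on $d$. Let $g$ be the received word.

\paragraph{Restricting the list.}
We pass to random hyperplanes, one after another, until the dimension is a constant. Most members of the list stay close to $g$, so it suffices to show that most of them also stay distinct. Suppose that two members merge on a hyperplane $\{z=0\}$. After subtracting one of them from everything, we have a nonzero codeword $f_z$ which is close to $g$ and vanishes on $\{z=0\}$. We must show that few affine functions $z$ admit such an $f_z$.

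\paragraph{Using the induction hypothesis.}
Suppose that many do, and pick $z_1,\ldots,z_m$ at random among them, where $m$ is a large constant. Since $f_{z_i}$ is divisible by $z_i$, it has degree at most $d-1$ on each of the $q$ subspaces $\{z_1=\cdots=z_m=a\}$. It is also close to $g$ there, so by induction it has boundedly many possible restrictions. Hence $d+2$ of the $f_{z_i}$ have the same restrictions. As the subspaces are random, any two of these polynomials agree wherever $z_i=z_j$.

\paragraph{Adding a variable.}
This is exactly the condition under which the $d+2$ polynomials can be written as $f_{z_i}(x)=F(x,z_i(x))$ for a single polynomial $F(x,t)$ of degree at most $d$. Any $d+1$ of them determine $F$. The remaining $z_j$ is then a fresh random function, so $F(x,t)$ is about as close to $g(x)$ as $F(x,z_j(x))$ is. But a polynomial at distance less than $\de(d)$ from $g(x)$ cannot depend on $t$. Thus the $d+2$ polynomials are equal, and a nonzero polynomial of degree at most $d$ cannot be divisible by $d+2$ independent affine functions.

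\paragraph{Sources of the ideas.}
Ending the proof by showing that a polynomial cannot depend on a variable which the received word ignores is an idea of \cite{BL14}. Lemma~\ref{lem:sz} below is the one-variable case of their Claim~4.2, and we prove it directly. Gluing polynomials on hyperplanes, and descending through dimensions with a summable loss from bad hyperplanes, come from the analysis of Reed-Muller tests in \cite{BKSSZ,HSS}. Interpolating a family of pairwise consistent local polynomials goes back at least to Raz and Safra \cite{RS97}. Identifying members of a list by their restrictions to a random subspace is standard in local list decoding \cite{GL,STV,GKZ08}. The new step is Lemma~\ref{lem:main}, which glues \emph{different} members of the list into one polynomial with an extra variable.

\section{Preliminaries}

\subsection{Notation}

Throughout, $\F=\F_q$ and $[m]=\{1,\ldots,m\}$. Constants implied by $O(\cdot)$ depend only on $q$ and $d$. For an affine subspace $A$, we write $\dist_A(f,g)=\Pr_{x\in A}[f(x)\ne g(x)]$. An \emph{affine function} is an element of $\calP_1(\F^n)$, possibly constant. We call affine functions \emph{transverse} if their linear parts are linearly independent. A transverse family can be completed to a system of affine coordinates.

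\subsection{Polynomials}

In any affine coordinates, an $\F$-valued function on an affine space is given by a unique polynomial whose individual degrees are less than $q$. Monomials and degrees always refer to this representation. The total degree does not depend on the coordinates, and it does not increase on restriction to an affine subspace.

\begin{fact}[\cite{KLP68}]\label{fact:dist}
A nonzero function of degree at most $d$ on an affine space over $\F$ is nonzero on at least a $\de(d)$ fraction of the points.
\end{fact}

\begin{lem}\label{lem:drop}
Let $f\in\calP_d(\F^n)$ with $d\ge1$.
\begin{enumerate}
\item If $z$ is a nonconstant affine function and $f$ vanishes on $\{z=0\}$, then $f$ has degree at most $d-1$ on $\{z=a\}$ for every $a\in\F$.
\item If $z_1,\ldots,z_{d+1}$ are transverse and $f$ vanishes on each $\{z_i=0\}$, then $f=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Use the given affine functions as coordinates. A polynomial vanishes on a coordinate hyperplane exactly when each of its monomials contains that coordinate. Both parts follow.
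\end{proof}

\begin{lem}\label{lem:sz}
Let $F\in\calP_d(\F^n\times\F)$ and $g:\F^n\to\F$. If $\Pr_{x,t}[F(x,t)\ne g(x)]<\de(d)$, then $F$ does not depend on $t$.
\end{lem}

\begin{proof}
Suppose that $F$ has degree $r\ge1$ in $t$, with leading coefficient $h(x)$. Choose distinct $a_1,\ldots,a_r\in\F$ and put $G(x,t)=h(x)\prod_{i}(t-a_i)$. Then $G$ is nonzero and has degree at most $d$. Whenever $h(x)\ne0$, the polynomial $F(x,\cdot)-g(x)$ has at most $r$ roots, while $G(x,\cdot)$ has exactly $r$. Hence $\Pr[F\ne g]\ge\Pr[G\ne0]\ge\de(d)$.
\end{proof}

\section{Gluing and Sampling}

\begin{lem}[Gluing]\label{lem:glue}
Let $d\ge1$, let $(z_i)_{i\in J}$ be transverse affine functions on $\F^n$, and let $f_i\in\calP_d(\F^n)$ satisfy $f_i=f_j$ on $\{z_i=z_j\}$ for all $i,j\in J$. Then there is $F\in\calP_d(\F^n\times\F)$ such that
$$F(x,z_i(x))=f_i(x)\qquad\text{for all $i\in J$ and $x\in\F^n$.}$$
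If $|J|\ge d+1$, then $F$ is unique.
\end{lem}

\begin{proof}
The functions $u_i=t-z_i(x)$ are transverse on $\F^n\times\F$. Complete them to a coordinate system. Let $p_i$ be the restriction of $(x,t)\mapsto f_i(x)$ to $\{u_i=0\}$, written in the coordinates other than $u_i$. By hypothesis $p_i=p_j$ on $\{u_i=u_j=0\}$, so a monomial containing neither $u_i$ nor $u_j$ has the same coefficient in $p_i$ and $p_j$. We may therefore define $F$ by giving each monomial that omits some $u_i$ its coefficient in $p_i$, and every other monomial the coefficient zero. Setting $u_i=0$ in $F$ gives $p_i$, as required. Uniqueness follows from Lemma~\ref{lem:drop}(2), applied to the difference of two solutions.
\end{proof}

\begin{lem}[Sampling]\label{lem:sample}
Let $X$ be an affine space over $\F$, let $S\subseteq X$ and let $\eta>0$. Let $A$ be either
\begin{enumerate}
\item[(a)] a uniformly random $k$-dimensional affine subspace of $X$, or
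\item[(b)] when $X=\F^k\times\F$, the graph of a uniformly random affine function on $\F^k$.
\end{enumerate}
Then the densities of $S\cap A$ in $A$ and of $S$ in $X$ differ by less than $\eta$, except with probability at most $\eta^{-2}q^{-k}$.
\end{lem}

\begin{proof}
In both cases $|A|=q^k$, and each point lies in $A$ with probability $\theta=q^k/|X|$. Two distinct points both lie in $A$ with probability at most $\theta^2$: this probability is $\frac{q^k(q^k-1)}{|X|(|X|-1)}$ in case (a), and $0$ or $q^{-2}$ in case (b). So $|S\cap A|$ has mean $\theta|S|$ and variance at most $\theta|S|\le q^k$. Apply Chebyshev's inequality.
\end{proof}

Theorems~\ref{THM:main} and~\ref{THM:main2} both use the following setup. Choose a uniformly random system $y_1,\ldots,y_n$ of affine coordinates on $\F^n$, and put
$$
V_k=\{y_{k+1}=\cdots=y_n=0\},\qquad V_{k,a}=V_k\cap\{y_k=a\}\quad(a\in\F).
$$
Thus $V_n=\F^n$ and $V_{k,0}=V_{k-1}$. Given a word $g$, a number $\eps>0$ and an integer $n_0<n$, call a function $f$ \emph{typical} if
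$$
\dist_{V_{k,a}}(f,g)\le\dist(f,g)+\eps/2\qquad\text{for all $n_0<k\le n$ and $a\in\F$.}
$$
Each $V_{k,a}$ is a uniformly random affine subspace of dimension $k-1$. By Lemma~\ref{lem:sample}, every fixed $f$ satisfies
\begin{equation}\label{eq:typical}
\Pr[f\text{ is not typical}]\le\sum_{k>n_0}q\cdot4\eps^{-2}q^{-(k-1)}\le\frac14\qquad\text{provided that } q^{n_0}\ge32q\,\eps^{-2}.
\end{equation}

\section{Proof of Theorem~\ref{THM:main}}

\restate{Theorem~\ref{THM:main}}{Let $d\ge0$ and $\eps>0$. For all $n\ge1$, $\ell(n,d,\de(d)-\eps)\le c_{q,d,\eps}$.}

We induct on $d$. For $d=0$ there are only $q$ codewords. Fix $d\ge1$, and assume the theorem for degree $d-1$. We may take $\eps\le1$, since otherwise the list is empty.

\begin{define}
A nonconstant affine function $z$ is \emph{$\eps$-bad} for $g:\F^n\to\F$ if some nonzero $f\in\calP_d(\F^n)$ vanishes on $\{z=0\}$ and satisfies $\dist_{\{z=a\}}(f,g)\le\de(d)-\eps$ for every $a\in\F$. We call such an $f$ a \emph{witness} for $z$.
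\end{define}

\begin{lem}\label{lem:main}
Assume Theorem~\ref{THM:main} for degree $d-1$. There are $C$ and $m$, depending only on $q$ and $d$, with the following property. For all $n\ge1$, $0<\eps\le1$ and $g:\F^n\to\F$, the fraction of nonconstant affine functions that are $\eps$-bad for $g$ is at most $(C\eps^{-2}q^{-n})^{1/m}$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{THM:main} assuming Lemma~\ref{lem:main}]
Let $n_0$ be the least integer such that
$$
q^{n_0}\ge32q\,\eps^{-2}\qquad\text{and}\qquad\sum_{k>n_0}\left(4C\eps^{-2}q^{-k}\right)^{1/m}\le\frac14 .
$$
The series is geometric, so $q^{n_0}=O(\eps^{-2})$. We show that
\begin{equation}\label{eq:reduce}
\ell(n,d,\de(d)-\eps)\le2\,\ell\big(\min(n,n_0),d,\de(d)\big).
\end{equation}
This suffices, as the right side is at most $2q^{q^{n_0}}$.

We may assume $n>n_0$. Fix $g$, let $L$ be the set of codewords within distance $\de(d)-\eps$ of $g$, and choose random coordinates $y_1,\ldots,y_n$. Call $f\in L$ \emph{isolated} if there is no $k>n_0$ for which $y_k|_{V_k}$ is $(\eps/2)$-bad for the word $(g-f)|_{V_k}$. Given $y_{k+1},\ldots,y_n$, the restriction $y_k|_{V_k}$ is a uniformly random nonconstant affine function on $V_k$. So by Lemma~\ref{lem:main} and the choice of $n_0$, each $f\in L$ is isolated with probability at least $3/4$. Together with \eqref{eq:typical}, this lets us fix coordinates for which at least half of the members of $L$ are both typical and isolated.

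These members have distinct restrictions to $V_{n_0}$. Indeed, suppose that two of them, $f\ne f'$, agree on $V_{n_0}$, and let $k>n_0$ be least such that they differ somewhere on $V_k$. Then $(f'-f)|_{V_k}$ is nonzero and vanishes on $V_{k,0}$. Since $f'$ is typical, $f'-f$ is within distance $\de(d)-\eps/2$ of $g-f$ on every $V_{k,a}$. It is therefore a witness for $y_k|_{V_k}$, which contradicts the isolation of $f$.

Finally, a typical member of $L$ is within distance $\de(d)$ of $g$ on $V_{n_0}=V_{n_0+1,0}$. This proves \eqref{eq:reduce}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:main}}

Put $\sigma=(\de(d-1)-\de(d))/2>0$. Since $\de(d)+\sigma=\de(d-1)-\sigma$, the induction hypothesis gives an integer $\ell_0=\ell_0(q,d)$ such that
$$
\ell(k,d-1,\de(d)+\sigma)\le\ell_0\qquad\text{for all }k\ge1.
$$
Let $m=(d+1)\ell_0^q+1$. We will take $C\ge q^m$, so we may assume $n>m$. Fix a witness $f_z$ for each $\eps$-bad $z$, and put $f_z=0$ for every other affine function $z$.

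Choose affine functions $z_1,\ldots,z_m$ on $\F^n$ uniformly and independently, and write
$$
f_i=f_{z_i},\qquad W_a=\{z_1=\cdots=z_m=a\}\quad(a\in\F).
$$
For each $I\subseteq[m]$ of size $d+1$, let $F_I$ be the unique polynomial that Lemma~\ref{lem:glue} gives for $(z_i,f_i)_{i\in I}$ if its hypotheses hold, and let $F_I=0$ otherwise. Note that $F_I$ depends only on $(z_i)_{i\in I}$.

\begin{clm}\label{clm:generic}
Except with probability $O(\eps^{-2}q^{-n})$, the functions $z_1,\ldots,z_m$ are transverse and the following hold.
\begin{enumerate}
\item[(i)] $\dist_{W_a}(f_i,g)<\dist_{\{z_i=a\}}(f_i,g)+\sigma$ for all $i$ and $a$.
\item[(ii)] $\dist_{\{z_i=z_j=a\}}(f_i,f_j)<\dist_{W_a}(f_i,f_j)+\sigma$ for all $i\ne j$ and $a$.
\item[(iii)] $\Pr_{x,t}[F_I(x,t)\ne g(x)]<\Pr_x[F_I(x,z_j(x))\ne g(x)]+\eps$ for all $I$ and $j\notin I$.
\end{enumerate}
\end{clm}

\begin{proof}
Transversality fails with probability at most $\sum_{i\le m}q^{i-1-n}\le q^{m-n}$.

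For (i), condition on transversality and on $z_i$, which fixes $f_i$. The conditional distribution is invariant under affine bijections that preserve $z_i$. Hence $W_a$ is a uniformly random affine subspace of $\{z_i=a\}$ of dimension $n-m$. For (ii), condition on $z_j$ as well; then $W_a$ is uniformly random in $\{z_i=z_j=a\}$. By Lemma~\ref{lem:sample}(a), each inequality in (i) and (ii) fails with conditional probability at most $\sigma^{-2}q^{m-n}$.

For (iii), condition only on $(z_i)_{i\in I}$. This fixes $F_I$ and leaves $z_j$ uniform. By Lemma~\ref{lem:sample}(b), the inequality fails with probability at most $\eps^{-2}q^{-n}$.

The parameters $m$ and $\sigma$, and the number of inequalities, depend only on $q$ and $d$. A union bound completes the proof.
\end{proof}

\begin{clm}\label{clm:notall}
If $z_1,\ldots,z_m$ are transverse and (i)--(iii) hold, then some $z_i$ is not $\eps$-bad.
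\end{clm}

\begin{proof}
Suppose that all of them are $\eps$-bad. By Lemma~\ref{lem:drop}(1), $f_i$ has degree at most $d-1$ on $\{z_i=a\}$, and hence on $W_a$. By (i), it is within distance $\de(d)+\sigma$ of $g$ on $W_a$. So the tuple $(f_i|_{W_a})_{a\in\F}$ takes at most $\ell_0^q$ values as $i$ varies. By the choice of $m$, it is the same for all $i$ in some set $J$ of size $d+2$.

Let $i,j\in J$ be distinct and let $a\in\F$. On $\{z_i=z_j=a\}$, the difference $f_i-f_j$ has degree at most $d-1$. By (ii), it is nonzero on less than a $\sigma<\de(d-1)$ fraction of that subspace, so it vanishes there by Fact~\ref{fact:dist}. As $a$ was arbitrary, $f_i=f_j$ on $\{z_i=z_j\}$.

Lemma~\ref{lem:glue} now gives $F$ of degree at most $d$ with $F(x,z_i(x))=f_i(x)$ for all $i\in J$. Write $J=I\cup\{j\}$ with $|I|=d+1$. By uniqueness $F=F_I$, so (iii) yields
$$
\Pr_{x,t}[F(x,t)\ne g(x)]<\dist(f_j,g)+\eps\le\de(d).
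$$
The last step averages the defining inequality of a witness over $a$. By Lemma~\ref{lem:sz}, $F$ does not depend on $t$. Thus the witnesses $f_i$ with $i\in J$ are all the same polynomial. It vanishes on $\{z_i=0\}$ for every $i\in J$, so it is zero by Lemma~\ref{lem:drop}(2). This is a contradiction, since witnesses are nonzero.
\end{proof}

Let $\gamma$ be the fraction of nonconstant affine functions that are $\eps$-bad. At least half of all affine functions are nonconstant, so $z_1,\ldots,z_m$ are all $\eps$-bad with probability at least $(\gamma/2)^m$. The two claims give $(\gamma/2)^m=O(\eps^{-2}q^{-n})$, which proves Lemma~\ref{lem:main}. \qed

\section{Proof of Theorems~\ref{THM:main2} and~\ref{THM:poly}}

\restate{Theorem~\ref{THM:main2}}{Let $0\le e\le d$ and $\eps>0$. For all $n\ge1$, $\ell(n,d,\de(e)-\eps)\le\exp(c_{q,d,\eps}\,n^{d-e})$.}

\begin{proof}
Fix $e$ and induct on $d$. The case $d=e$ is Theorem~\ref{THM:main}, so let $d>e$ and $\eps\le1$. Let $n_0$ be least with $q^{n_0}\ge32q\,\eps^{-2}$. We may assume $n>n_0$, since otherwise there are at most $q^{q^{n_0}}$ codewords. Fix $g$, and let $L$ be its list at radius $\de(e)-\eps$. By \eqref{eq:typical}, we can fix coordinates for which at least half of the members of $L$ are typical. Let $T_k$ be the set of restrictions of these members to $V_k$. Fix $k>n_0$ and $f\in T_k$, and consider any $f'\in T_k$ that agrees with $f$ on $V_{k-1}$. On each of the $q$ subspaces $V_{k,a}$, the difference $f'-f$ has degree at most $d-1$ by Lemma~\ref{lem:drop}(1), and it is within distance $\de(e)-\eps/2$ of $g-f$. Therefore
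$$
|T_k|\le|T_{k-1}|\cdot\ell(k-1,d-1,\de(e)-\eps/2)^q\le|T_{k-1}|\cdot\exp\left(q\,c_{q,d-1,\eps/2}\,n^{d-1-e}\right).
$$
Multiplying over $n_0<k\le n$ gives $|L|\le2|T_n|\le2q^{q^{n_0}}\exp\left(q\,c_{q,d-1,\eps/2}\,n^{d-e}\right)$.
\end{proof}

\restate{Theorem~\ref{THM:poly}}{For all $n\ge1$ and $0<\eps\le1/2$, $\ell(n,d,\de(d)-\eps)\le\eps^{-c(q,d)}$.}

\begin{proof}
The case $d=0$ is trivial. For $d\ge1$, apply Theorem~\ref{THM:main2} with $e=d-1$ and with the constant $\de(d-1)-\de(d)$ in place of $\eps$. This gives $\ell(k,d,\de(d))\le\exp(O(k))$ for all $k\ge1$. Substitute this into \eqref{eq:reduce}, where $n_0=O(\log(1/\eps))$.
\end{proof}

\section{Open Problems}

Our bound on the exponent in Theorem~\ref{THM:poly} grows like an iterated exponential in $d$. The reason is that the number $m$ of hyperplanes in Lemma~\ref{lem:main} exceeds the list size for degree $d-1$. Can the exponent be taken linear in $d$ for each fixed $q$, as it can for $q=2$ by \cite{GKZ08}? It would also be interesting to know how the list size depends on $q$ when $d$ and $\eps$ are fixed.

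\end{document}
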